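\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{geometry}

\title{Minimal surfaces and hyperk\"ahler structures\\ of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TS}{\mathcal{T}(S)}
\newcommand{\XS}{\mathcal{X}}
\newcommand{\HG}{\mathcal{H}_G}
\newcommand{\AFS}{\mathcal{AF}(S)}
\newcommand{\QFS}{\mathcal{QF}(S)}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Bel}{\mathcal{B}}
\newcommand{\met}{\mathsf{g}}
\newcommand{\II}{\mathit{I\!I}}
\newcommand{\PSL}{\mathit{PSL}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\sgn}{sgn}
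\DeclareMathOperator{\Ext}{Ext}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainintro}{Theorem \ref{main}}
\newtheorem*{leastintro}{Theorem \ref{least}}

\begin{document}

\maketitle

For a closed surface $S$ of genus at least $2$ and any complex semisimple Lie group $G$, we show that the Goldman form and a tautological symplectic form on the moduli space of equivariant minimal surfaces in the symmetric space of $G$ belong to one pseudo-hyperk\"ahler structure. Minus the area is a K\"ahler potential, and the signature is computed from the Morse index. The case $G=\PSL_2(\C)$ contains the identity $\omega_{\cal H}=-\im\omega_G$ of Taubes and Loustau, as well as Donaldson's metric on almost-Fuchsian space.

\setcounter{tocdepth}{2}
\tableofcontents

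\section{Introduction}

Fix a closed oriented surface $S$ of genus $g\geqslant 2$ and a connected complex semisimple Lie group $G$, with maximal compact subgroup $G_c$. Put $n=(g-1)\dim_\C G$. The following objects will be compared; they are defined in sections \ref{secchar} and \ref{secmin}.

\begin{itemize}
\item The character variety $\XS$ of irreducible representations $\pi_1(S)\to G$ has complex dimension $2n$. It carries Goldman's complex symplectic form $\omega_G$.
\item The moduli space $\HG$ of equivariant branched minimal surfaces in $G/G_c$ is the set of pairs $(X,\rho)\in\TS\times\XS$ such that the $\rho$-equivariant harmonic map from $\tilde X$ is weakly conformal. Equivalently, $X$ is a critical point of the energy $E_\rho$ on Teichm\"uller space $\TS$. It has a Morse index $\ind$ and a nullity $\nul$.
\item There is a tautological complex one-form $\Xi$ on $\HG$. For immersed surfaces in $\HH^3$, the second fundamental form defines a map $\Psi$ to $T^*\TS$, and $\Xi$ is the pull-back of the canonical one-form $\xi$. In that case $\re d\Xi$ is Taubes' symplectic form $\omega_{\cal H}$.
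\end{itemize}

Loustau \cite{Lou} proved by means of a renormalized volume that $\omega_{\cal H}=-\im\omega_G$ on the almost-Fuchsian space $\AFS$. Up to normalization, Taubes \cite{Tau} has this identity on his whole space of minimal hyperbolic germs. On $\AFS$ it is part of a richer structure: both sides are the same K\"ahler form of Donaldson's hyperk\"ahler metric \cite{Don03,Hod,Tra}. El Emam, Mazzoli, Rungi, Seppi and Tamburelli \cite{EMRST} recently continued this metric analytically to a connected space of nondegenerate complex minimal surfaces. All of these results are in rank one. In higher rank, Collier, Toulisse and Wentworth \cite{CTW} showed that $\re\omega_G$ is compatible with the complex structure that $\HG$ inherits from Higgs bundles. They obtained pseudo-K\"ahler metrics on some real character varieties, including the rank two Hitchin components, which were also treated by El Emam and Sagman \cite{ES}.

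We construct the full quaternionic structure for every $G$. Call \emph{branch} a smooth family of minimal surfaces parametrized by its holonomy in an open set $U\subset\XS$. Every nondegenerate minimal surface lies on a branch. For almost every $\rho$, so does every $\rho$-equivariant minimal surface (Proposition \ref{sard}).

\begin{mainintro}
Every branch carries a pseudo-hyperk\"ahler structure $(\met,I,J,K)$ whose K\"ahler forms satisfy
\[
\omega_G=\omega_1-i\omega_3~,\qquad i\,d\Xi=\omega_2+i\omega_3~.
\]
Here $J$ is the complex structure of $\XS$, and $\omega_2=-i\partial\bar\partial\Ar$, where $\Ar$ is the area. The signature of $\met$ is $(4p,4n-4p)$, with
\[
p=3g-3-\ind-\tfrac12\nul~.
\]
\end{mainintro}

Loustau's theorem is recovered by reading $\omega_3$ in these two ways. The surfaces are not assumed to be immersed, stable, unique or nondegenerate. Choosing surfaces of least area gives a canonical metric on the character variety itself:

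\begin{leastintro}
The set of irreducible Anosov representations has an open subset of full measure, invariant under the mapping class group, on which minus the least area is the K\"ahler potential of an invariant pseudo-hyperk\"ahler structure with $\omega_G=\omega_1-i\omega_3$.
\end{leastintro}

For $G$ adjoint and simple of rank two, this subset contains the Hitchin component, which is totally geodesic and inherits the metric of \cite{ES,CTW} (Corollary \ref{ranktwo}). We also show that the projection $T^*\TS\to\TS$ has a higher rank counterpart, an $I$-holomorphic Lagrangian fibration over Labourie's bundle of differentials (Theorem \ref{fibration}).

\medskip
The proof goes as follows. A harmonic map comes with flat connections $D_\lambda$, $\lambda\in\C^*$. When the Riemann surface varies, the pull-back of $\omega_G$ by $D_\lambda$ is a Laurent polynomial with terms from $\lambda^{-2}$ to $\lambda^2$. The two extreme terms vanish on $\HG$, which leaves the shape of a twistor family \cite{HKLR}. We compute the three remaining terms by Hodge theory and diagonalize them together with the Hessian of the energy. This gives the quaternionic relations and the signature at once.

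\begin{center}
\rule{120pt}{.5pt}
\end{center}

\emph{Note:} The operator $\Theta$ below, the Hermitian part of the Hessian in Proposition \ref{tangent} and the Hermitian form in \eqref{om1} are, in other notation, those of \cite{CTW}; see also \cite{Tol,Tos,Hit26}. The use of the energy as a K\"ahler potential on a fixed Riemann surface is due to Hitchin \cite{Hit87}. The idea of relating a pseudo-K\"ahler signature to the Morse index is Ejiri's \cite{Eji}, for minimal surfaces in flat tori. From memory, an indefinite extension of Donaldson's metric over Taubes' space was announced by Bonsante, Loustau, Sanders and Seppi. We have not seen a written account of it. In view of this and of \cite{EMRST}, we claim no priority for the existence of the metric on nondegenerate immersed surfaces in $\HH^3$.

\bigskip

\emph{Structure of the paper:} Section \ref{secchar} describes tangent vectors to $\TS\times\XS$ by harmonic forms. Section \ref{secmin} computes the Hessian of the energy and the symplectic forms along $\HG$. The main theorem is proved in section \ref{sechk}, and its consequences are drawn in section \ref{seccons}.

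\section{Character varieties and harmonic maps}\label{secchar}

\subsection{The character variety}

Write $\mathfrak g=\mathfrak k\oplus i\mathfrak k$, where $\mathfrak k$ is the Lie algebra of $G_c$. Let $\eta\mapsto\eta^*$ be the antilinear involution equal to $-1$ on $\mathfrak k$. Let $B$ be a positive multiple of the Killing form, the trace form if $\mathfrak g=\mathfrak{sl}_2(\C)$. Then $B(\eta,\eta^*)>0$ for $\eta\neq0$, and $B(\eta^*,\zeta^*)=\overline{B(\eta,\zeta)}$. We give $G/G_c$ the metric defined by $2B$ on $i\mathfrak k$, so that $\HH^3$ has curvature $-1$.

A representation is \emph{irreducible} if its image lies in no proper parabolic subgroup. Conjugacy classes of irreducible representations form a complex orbifold $\XS$ of dimension $2n$, and we work in orbifold charts without further comment. Let $D$ be the flat connection with holonomy $\rho$, and $\Omega^k$ the space of smooth $k$-forms with values in the adjoint bundle. Then $T_\rho\XS=H^1(\Omega^\bullet,D)$, and Goldman's form \cite{Gol} is induced by the skew-symmetric pairing
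\[
\omega(\sigma,\sigma')=\int_S B(\sigma\wedge\sigma')~,\qquad \sigma,\sigma'\in\Omega^1~.
\]

\subsection{Harmonic maps and the energy}

For $x=(X,\rho)\in\TS\times\XS$ there is a unique $\rho$-equivariant harmonic map $f:\tilde X\to G/G_c$ \cite{Don87,Cor}. It depends real-analytically on $x$ (\cite{Sle}, \cite[Theorem 4.23]{CTW}). It gives a decomposition $D=A+\psi$, where $A$ is a $G_c$-connection and $\psi=\Phi+\Phi^*$ with $\Phi$ of type $(1,0)$. Hitchin's equations hold:
\[
\bar\partial_A\Phi=0~,\qquad F_A+[\Phi\wedge\Phi^*]=0~.
\]
Equivalently, $D_\lambda=A+\lambda^{-1}\Phi+\lambda\Phi^*$ is flat for all $\lambda\in\C^*$. The quadratic differential $q=B(\Phi,\Phi)$ is holomorphic and vanishes exactly when $f$ is weakly conformal. The energy of $f$ is
\[
E(X,\rho)=E_\rho(X)=\omega(\psi,*\psi)~,\qquad *\psi=-i\Phi+i\Phi^*~.
\]

To differentiate at $x$, fix a complex vector space $\Bel$ of smooth Beltrami differentials on $X$ that maps isomorphically to $T_X\TS$. We represent points near $X$ by the complex structures with Beltrami coefficient in $\Bel$, and we choose $(A,\Phi)$ smoothly on a fixed $G_c$-bundle. A real tangent vector $u$ at $x$ then has a component $\mu\in\Bel$ along $\TS$, and its component along $\XS$ is the class of $\partial_uD$. Since $\Phi$ remains of type $(1,0)$, we have $(\partial_u\Phi)^{0,1}=\mu\Phi$.

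\begin{lemma}\label{firstvar}
The form $*\psi$ is $D$-closed, and
\[
dE(u)=2\re\omega(\partial_uD,*\psi)+4\im\omega(\Phi,\mu\Phi)~.
\]
\end{lemma}

\begin{proof}
Harmonicity reads $d_A{*\psi}=0$, and $[\psi\wedge*\psi]=0$ by symmetry. This gives the first claim. Next, $dE(u)=2\omega(\partial_u\psi,*\psi)+\omega(\psi,(\partial_u*)\psi)$. The number $\omega(\partial_u\psi,*\psi)$ is real and $\omega(\partial_uA,*\psi)$ is imaginary, which accounts for the first term. Differentiating $*\Phi=-i\Phi$ gives $(\partial_u*)\Phi=-2i\mu\Phi$, which accounts for the second.
\end{proof}

\subsection{Hodge theory}

Following \cite{Sim}, set $D''=\bar\partial_A+\Phi$ and $D'=\partial_A+\Phi^*$. These operators have square zero and anticommute. For $\sigma,\sigma'\in\Omega^1$ put
\[
\iota\sigma=(\sigma^{1,0})^*-(\sigma^{0,1})^*~,\qquad \langle\sigma,\sigma'\rangle=i\,\omega(\sigma,\iota\sigma')~.
\]
Then $\langle\cdot,\cdot\rangle$ is the $L^2$ Hermitian product, linear in the first variable. The map $\iota$ is antiunitary and $\iota^2=-1$. Let $\V=\ker D'\cap\ker D''\subset\Omega^1$, and let $\Pi$ be the orthogonal projection onto $\V$. We recall the standard facts that we need.

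\begin{lemma}\label{hodge}
There is an orthogonal decomposition $\Omega^1=\V\oplus D''\Omega^0\oplus D'\Omega^0$, and $\Pi$ commutes with $\iota$. If $\lambda\in\C$ and $\sigma,\sigma'$ are $(D''+\lambda D')$-closed, then $\sigma-\Pi\sigma$ is $(D''+\lambda D')$-exact and $\omega(\sigma,\sigma')=\omega(\Pi\sigma,\Pi\sigma')$.
\end{lemma}

\begin{proof}
For $\eta\in\Omega^0$ we have $\iota D''\eta=-D'\eta^*$, and Stokes' formula gives
\begin{equation}\label{stokes}
\omega(D''\eta,\sigma)=-\int_SB(\eta,D''\sigma)~,\qquad \omega(D'\eta,\sigma)=-\int_SB(\eta,D'\sigma)~.
\end{equation}
Hence $(D''\Omega^0)^\perp=\ker D'$ and $(D'\Omega^0)^\perp=\ker D''$. Both operators have injective symbol on $\Omega^0$, so elliptic theory gives the decomposition. The map $\iota$ exchanges the last two summands and therefore preserves $\V$.

If $\sigma=\Pi\sigma+D''\eta+D'\zeta$ is $(D''+\lambda D')$-closed, then $D''D'(\zeta-\lambda\eta)=0$. So $D'(\zeta-\lambda\eta)$ lies in $\V\cap D'\Omega^0=0$, and $\sigma=\Pi\sigma+(D''+\lambda D')\eta$. The last claim follows from \eqref{stokes}.
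\end{proof}

Taking $\lambda=1$ identifies $\V$ with $T_\rho\XS$, so $\dim_\C\V=2n$.

\subsection{Tangent vectors as harmonic forms}

For $\mu\in\Bel$, the $(0,1)$-form $\mu\Phi$ is $D''$-closed. We can therefore write
\begin{equation}\label{theta}
\mu\Phi=\Theta\mu+D''\eta_\mu~,\qquad \Theta\mu=\Pi(\mu\Phi)~,
\end{equation}
with $\eta_\mu$ complex linear in $\mu$. Two $(0,1)$-forms pair to zero, so Lemma \ref{hodge} gives
\begin{equation}\label{isotropic}
\omega(\Theta\mu,\Theta\nu)=0\qquad(\mu,\nu\in\Bel)~.
\end{equation}
To a tangent vector $u$ we attach
\[
v=(\partial_u\Phi)^{1,0}+(\partial_uA)^{0,1}~,\qquad w=\Pi v~,\qquad a=\Theta\mu~,
\]
\[
c_\lambda(u)=\lambda^{-1}a+w+\lambda\,\iota w-\lambda^2\iota a\in\V~.
\]
The data of a second vector $u'$ are denoted $\mu',w',a'$.

\begin{propo}\label{coords}~
\begin{enumerate}
\item[$(i)$] $v=w+D'\eta_\mu+D''\zeta$ for some $\zeta\in\Omega^0$.
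\item[$(ii)$] The map $u\mapsto(\mu,w)$ is a real isomorphism onto $\Bel\oplus\V$. The component of $u$ along $\XS$ vanishes if and only if $w=\iota a$.
\item[$(iii)$] $\omega(\partial_uD_\lambda,\partial_{u'}D_\lambda)=\lambda^{-1}\omega(c_\lambda(u),c_\lambda(u'))$ for all $\lambda\in\C^*$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $m_\lambda$ multiply $(1,0)$-forms by $\lambda$ and fix $(0,1)$-forms. On $\Omega^1$ we have
\[
(D''+\lambda D')\,m_\lambda=\lambda D_\lambda~,\qquad \omega(m_\lambda\,\cdot\,,m_\lambda\,\cdot)=\lambda\,\omega~.
\]
Using $(\partial_uA)^*=-\partial_uA$, we find
\[
m_\lambda\,\partial_uD_\lambda=\lambda^{-1}\mu\Phi+v+\lambda\,\iota v-\lambda^2\iota(\mu\Phi)~.
\]
Since $D_\lambda$ stays flat, this form is $(D''+\lambda D')$-closed. Its projection to $\V$ is $c_\lambda(u)$, so $(iii)$ follows from Lemma \ref{hodge}.

The coefficient of $\lambda^0$ in the closedness equation is $D''v+D'(\mu\Phi)=0$. By \eqref{theta}, this says that $v-D'\eta_\mu$ is $D''$-closed, which gives $(i)$.

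The component of $u$ along $\XS$ is $c_1(u)=(1+\iota)(w-\iota a)$. As $(1-\iota)(1+\iota)=2$, the real linear map $1+\iota$ is invertible, and $(ii)$ follows.
\end{proof}

\section{Minimal surfaces and their moduli space}\label{secmin}

\subsection{The moduli space and its branches}

Let $\HG=\{q=0\}\subset\TS\times\XS$. Its points are the equivariant branched minimal surfaces, together with the constant maps when $\rho$ is unitary. On $\HG$ the energy equals the area, which we denote by $\Ar$.

By Lemma \ref{firstvar}, $(X,\rho)\in\HG$ if and only if $X$ is a critical point of $E_\rho$. We write $H$ for the Hessian of $E_\rho$ at $X$, and $\ind$ and $\nul$ for its index and nullity.\footnote{For an immersion, $\ind$ is the usual equivariant Morse index of the area; see \cite[\S4.2]{SS}. We do not use this fact.} The surface is \emph{nondegenerate} if $\nul=0$.

A \emph{branch} over an open set $U\subset\XS$ is a smooth map $\rho\mapsto X(\rho)$ whose graph lies in $\HG$. We identify the graph with $U$.

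\begin{propo}\label{sard}
Near a nondegenerate point, $\HG$ is a branch. For $\rho$ outside a set of measure zero, every point $(X,\rho)\in\HG$ lies on a branch.
\end{propo}

\begin{proof}
The first claim is the implicit function theorem. For the second, the real analytic set $\HG$ is a countable union of submanifolds. By Sard's theorem, almost every $\rho$ is a regular value of the projection of each of them to $\XS$. A submersion has a local section through each point.
\end{proof}

\subsection{Tangent space and Hessian of the energy}

Fix $x\in\HG$. Define a complex bilinear form $R$ on $\Bel$ by
\[
iR(\mu,\nu)=\omega(D'\eta_\mu,D''\eta_\nu)~.
\]
It is symmetric, because by \eqref{stokes}
\[
\omega(D'\eta,D''\zeta)=-\int_SB(\eta,D'D''\zeta)=\int_SB(\eta,D''D'\zeta)=\omega(D'\zeta,D''\eta)~.
\]
Let $T_x\HG$ be the kernel of the linearization of $q$ at $x$. It contains the tangent space of any branch through $x$, and equals it if $x$ is nondegenerate.

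\begin{propo}\label{tangent}
A vector $u$ lies in $T_x\HG$ if and only if
\begin{equation}\label{constraint}
\omega(w,\Theta\nu)=-iR(\mu,\nu)\qquad\text{for all }\nu\in\Bel~.
\end{equation}
The Hessian of the energy is
\begin{equation}\label{hessian}
H(\mu,\nu)=8\re\big(\langle\Theta\mu,\Theta\nu\rangle+R(\mu,\nu)\big)~.
\end{equation}
\end{propo}

\begin{proof}
Extend $\nu\in\Bel$ to a vector field on $\TS$ near $X$, and consider the function $F_\nu=\omega(\Phi,\nu\Phi)$. Up to a constant, it is the natural pairing of $q$ with $\nu$. Hence $T_x\HG=\bigcap_\nu\ker dF_\nu$. Since $q=0$ at $x$, only $\partial_uq=2B(\Phi,v^{1,0})$ contributes to the derivative, and $dF_\nu(u)=2\omega(v,\nu\Phi)$. Insert Proposition \ref{coords}$(i)$ and \eqref{theta}, and use \eqref{stokes}:
\[
dF_\nu(u)=2\big(\omega(w,\Theta\nu)+iR(\mu,\nu)\big)~.
\]
This proves \eqref{constraint}. By Lemma \ref{firstvar}, $H(\mu,\nu)=4\im dF_\nu(u)$, where $u$ has components $\mu$ along $\TS$ and $0$ along $\XS$. For this vector $w=\iota\Theta\mu$, so $\omega(w,\Theta\nu)=i\langle\Theta\nu,\Theta\mu\rangle$. This proves \eqref{hessian}.
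\end{proof}

\subsection{The tautological one-form, comparing symplectic structures}

Define a complex one-form on $\TS\times\XS$ by
\[
\Xi(u)=2i\,\omega(\Phi,\partial_uA)~.
\]
It does not depend on our choices. Indeed, changing the representatives by bundle automorphisms covering diffeomorphisms of $S$ adds to $\partial_uA$ a term $d_A\eta+F_A(V,\cdot)$, with $V$ a vector field on $S$. We have $\omega(\Phi,d_A\eta)=0$ because $d_A\Phi=0$. We have $B(\Phi\wedge F_A(V,\cdot))=0$ because $F_A=-[\Phi\wedge\Phi^*]$ and $B$ is invariant.

Define three closed real two-forms on $\TS\times\XS$ by
\[
\omega_1=\re\omega_G~,\qquad \omega_2+i\omega_3=i\,d\Xi~.
\]

\begin{propo}\label{forms}
On $T_x\HG$ we have $\omega_G=\omega_1-i\omega_3$, that is, $\re d\Xi=-\im\omega_G$. Moreover,
\begin{align}
\omega_1(u,u')&=2\im\langle w,w'\rangle-2\im\langle a,a'\rangle~,\label{om1}\\
(\omega_2+i\omega_3)(u,u')&=-2\omega(w,w')+2i\langle a,w'\rangle-2i\langle a',w\rangle~.\label{om23}
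\end{align}
\end{propo}

\begin{proof}
Expand $\omega(\partial_uD_\lambda,\partial_{u'}D_\lambda)=\sum_{k=-2}^2\lambda^k\varpi_k(u,u')$. Applying $\eta\mapsto\eta^*$ shows that $\varpi_{-k}=(-1)^k\overline{\varpi_k}$. Also
\[
\varpi_{-1}(u,u')=\omega(\partial_u\Phi,\partial_{u'}A)-\omega(\partial_{u'}\Phi,\partial_uA)=\tfrac1{2i}\,d\Xi(u,u')~.
\]
On the other hand, comparing coefficients in Proposition \ref{coords}$(iii)$ gives
\begin{align*}
\varpi_{-2}(u,u')&=\omega(a,w')+\omega(w,a')~,\\
\varpi_{-1}(u,u')&=\omega(w,w')+\omega(a,\iota w')+\omega(\iota w,a')~,\\
\varpi_0(u,u')&=\omega(w,\iota w')+\omega(\iota w,w')-\omega(a,\iota a')-\omega(\iota a,a')~.
\end{align*}
By \eqref{constraint}, the first line equals $iR(\mu',\mu)-iR(\mu,\mu')=0$. So $\varpi_{\pm2}=0$, and setting $\lambda=1$ yields
\[
\omega_G=\varpi_0+2i\im\varpi_{-1}=\varpi_0-i\re d\Xi~.
\]
Thus $\omega_1=\varpi_0$, while $\omega_2+i\omega_3=-2\varpi_{-1}$. It remains to substitute $\omega(\sigma,\iota\sigma')=-i\langle\sigma,\sigma'\rangle$.
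\end{proof}

\begin{propo}\label{potential}
On a branch, $\omega_2=-i\partial\bar\partial\Ar$ for the complex structure of $\XS$.
\end{propo}

\begin{proof}
Since $*\psi$ is $D$-closed, $\varepsilon(u)=\omega(\partial_uD,*\psi)$ is a complex linear function of the class of $\partial_uD$ in $T_\rho\XS$. As $q=0$, Lemma \ref{firstvar} gives $d\Ar=2\re\varepsilon$, so $\varepsilon=\partial\Ar$. Next,
\[
i\im\varepsilon(u)=\omega(\partial_uA,*\psi)=i\,\omega(\Phi,\partial_uA)-i\,\omega(\Phi^*,\partial_uA)=i\im\Xi(u)~.
\]
Therefore $\partial\Ar=\frac12d\Ar+i\im\Xi$. Differentiating, $\bar\partial\partial\Ar=i\im d\Xi=-i\omega_2$.
\end{proof}

\section{The hyperk\"ahler structure}\label{sechk}

A \emph{pseudo-hyperk\"ahler structure} is a pseudo-Riemannian metric $\met$ with three parallel orthogonal complex structures $I$, $J$, $K=IJ$. Its K\"ahler forms are $\met(I\cdot,\cdot)$, $\met(J\cdot,\cdot)$, $\met(K\cdot,\cdot)$. The model is $\C^2$, with coordinates $(Z,W)$, a sign $\epsilon=\pm1$, the metric $\epsilon(|dZ|^2+|dW|^2)$, $I=i$, and K\"ahler forms
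\begin{equation}\label{model}
\omega_1=\epsilon\,\tfrac i2\,(dZ\wedge d\bar Z+dW\wedge d\bar W)~,\qquad \omega_2+i\omega_3=\epsilon\,dZ\wedge dW~.
\end{equation}

\subsection{A simultaneous normal form}\label{normal}

Fix $x\in\HG$. The map $\Theta$ need not be injective, so we introduce
\[
N=\ker\Theta~,\qquad \Bel'=\{\mu\in\Bel : R(\mu,\nu)=0\text{ for all }\nu\in N\}~.
\]
The restriction of $R$ to $\Bel'$ descends to a symmetric bilinear form on the Hermitian space $\Theta(\Bel')\cong\Bel'/(\Bel'\cap N)$. By Takagi's factorization of complex symmetric matrices, this space has an orthonormal basis $e_1,\dots,e_s$ such that, for $\mu,\mu'\in\Bel'$,
\begin{equation}\label{takagi}
\Theta\mu=\sum_{k\leqslant s}z_ke_k~,\qquad R(\mu,\mu')=\sum_{k\leqslant s}\beta_kz_kz_k'~,\qquad \beta_k\geqslant0~.
\end{equation}

By \eqref{isotropic}, $\langle e_k,\iota e_l\rangle=-i\omega(e_k,e_l)=0$. Since $\iota$ is antiunitary with $\iota^2=-1$, we can add vectors $e_{s+1},\dots,e_n$ so that $(e_k,\iota e_k)_{k\leqslant n}$ is an orthonormal basis of $\V$. The only nonzero $\omega$-pairings in this basis are $\omega(e_k,\iota e_k)=-\omega(\iota e_k,e_k)=-i$. Put
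\[
\alpha_k=1\quad(k\leqslant s)~,\qquad \alpha_k=0,\ \ \beta_k=1\quad(k>s)~,\qquad \delta_k=\alpha_k^2-\beta_k^2~.
\]

\begin{lemma}\label{normalform}
There are real linear functions $z_k,y_k:T_x\HG\to\C$, for $1\leqslant k\leqslant n$, such that
\begin{equation}\label{zy}
a=\sum_k\alpha_kz_ke_k~,\qquad w=\sum_k\big(y_ke_k-\beta_kz_k\,\iota e_k\big)~.
\end{equation}
With $\zeta_k=\alpha_k\bar y_k+\beta_ky_k$, we have on $T_x\HG$
\begin{equation}\label{blocks}
\omega_1=i\sum_k\big(\delta_k\,dz_k\wedge d\bar z_k-dy_k\wedge d\bar y_k\big)~,\qquad
\omega_2+i\omega_3=2i\sum_kdz_k\wedge d\zeta_k~.
\end{equation}
\end{lemma}

\begin{proof}
Let $u\in T_x\HG$. Taking $\nu\in N$ in \eqref{constraint} shows that $\mu\in\Bel'$, so \eqref{takagi} defines $z_1,\dots,z_s$. Write $w=\sum(y_ke_k+t_k\,\iota e_k)$, so that $\omega(w,e_k)=it_k$. For $k\leqslant s$, choose $\nu\in\Bel'$ with $\Theta\nu=e_k$. Then \eqref{constraint} gives $t_k=-\beta_kz_k$. For $k>s$, define $z_k=-t_k$. This proves \eqref{zy}.

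Now substitute \eqref{zy} in \eqref{om1}, using $2\im(z\bar z')=-i\,(dz\wedge d\bar z)(u,u')$. This gives the formula for $\omega_1$. In \eqref{om23}, the first term becomes $2i\sum\beta_k\,dz_k\wedge dy_k$, and the other two become $2i\sum\alpha_k\,dz_k\wedge d\bar y_k$.
\end{proof}

\begin{lemma}\label{index}
If no $\delta_k$ vanishes, the number of positive $\delta_k$ is $3g-3-\ind-\frac12\nul$. If in addition $\Theta$ is injective, then $\nul=0$.
\end{lemma}

\begin{proof}
Write $\sgn$ for the number of positive squares of a real quadratic form minus the number of negative ones. For any subspace $N$, with $H$-orthogonal $N^\perp$,
\[
\sgn H=\sgn H|_N+\sgn H|_{N^\perp}~.
\]
To see this, divide by $\ker H$ and split off a maximal nondegenerate subspace of $N$. This reduces to the case where $N$ is isotropic, and then passing to $N^\perp/N$ only removes hyperbolic planes.

Apply this to $N=\ker\Theta$. By \eqref{hessian}, $H(\mu,\nu)=8\re R(\mu,\nu)$ for $\nu\in N$. Hence $N^\perp=\Bel'$. Multiplication by $i$ changes the sign of $H|_N$, so $\sgn H|_N=0$. On $\Bel'$, \eqref{hessian} and \eqref{takagi} give
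\[
H(\mu,\mu)=8\sum_{k\leqslant s}\Big((1+\beta_k)(\re z_k)^2+(1-\beta_k)(\im z_k)^2\Big)~,
\]
where $z_1,\dots,z_s$ are independent and no $\beta_k$ with $k\leqslant s$ equals $1$. Therefore
\[
6g-6-2\ind-\nul=\sgn H=2\,\#\{k\leqslant s:\beta_k<1\}=2\,\#\{k:\delta_k>0\}~.
\]
If $\Theta$ is injective, then $\Bel'=\Bel$ and $z_1,\dots,z_s$ are coordinates on $\Bel$. So $H$ is nondegenerate.
\end{proof}

\subsection{The quaternionic relations and the signature}

\begin{theorem}\label{main}
Let $G$ be a connected complex semisimple Lie group. Every branch $U$ of $\HG$ carries a unique pseudo-hyperk\"ahler structure $(\met,I,J,K)$ whose K\"ahler forms satisfy
\begin{equation}
\omega_G=\omega_1-i\omega_3~,\qquad i\,d\Xi=\omega_2+i\omega_3~.
\end{equation}
The complex structure $J$ is that of $\XS$, and $\omega_2=-i\partial\bar\partial\Ar$. The signature of $\met$ is $(4p,4n-4p)$, where
\begin{equation}
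p=3g-3-\ind-\tfrac12\nul~.
\end{equation}
\end{theorem}

\begin{proof}
The closed forms $\omega_1,\omega_2,\omega_3$ satisfy the two identities, by their definition and Proposition \ref{forms}.

Let $x=(X,\rho)$ be a point of the branch, and restrict $(z,y)$ to a linear map $T_\rho U\to\C^{2n}$. Both spaces have real dimension $4n$. The form $\omega_1$ is nondegenerate on $T_\rho U$, being the real part of a complex symplectic form. By \eqref{blocks}, it is pulled back from $\C^{2n}$. Hence $(z,y)$ is an isomorphism and no $\delta_k$ vanishes.

Since $d\zeta_k\wedge d\bar\zeta_k=-\delta_k\,dy_k\wedge d\bar y_k$, the functions $(z,\zeta)$ are also linear coordinates on $T_\rho U$, and
\[
\omega_1=i\sum_k\big(\delta_k\,dz_k\wedge d\bar z_k+\delta_k^{-1}d\zeta_k\wedge d\bar\zeta_k\big)~.
\]
Let $\epsilon_k$ be the sign of $\delta_k$, and set
\[
Z_k=\sqrt{2|\delta_k|}\;z_k~,\qquad W_k=i\epsilon_k\sqrt{2/|\delta_k|}\;\zeta_k~.
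\]
In these coordinates $(\omega_1,\omega_2,\omega_3)$ is the direct sum of $n$ copies of \eqref{model}, with signs $\epsilon_k$. We obtain $(\met,I,J,K)$ on $T_\rho U$, and Lemma \ref{index} gives the signature.

These tensors are determined by the three forms:
\[
\omega_2=\omega_3(I\cdot,\cdot)~,\quad \omega_3=\omega_1(J\cdot,\cdot)~,\quad \omega_1=\omega_2(K\cdot,\cdot)~,\quad \met=\omega_1(\cdot,I\cdot)~.
\]
So they are unique and smooth. Integrability is Hitchin's lemma \cite[Lemma 6.8]{Hit87}, whose proof needs no positivity. Indeed, the $(0,1)$-distribution of $I$ is the kernel of the closed form $\omega_2+i\omega_3$, hence is involutive. As $\omega_1$ is closed, $(\met,I)$ is pseudo-K\"ahler and $I$ is parallel. The same applies to $J$ and $K$.

Finally, $\omega_G$ is complex bilinear, so $\omega_1(iu,u')=\re\big(i\omega_G(u,u')\big)=\omega_3(u,u')$. Thus $J$ is the complex structure of $\XS$. The potential is given by Proposition \ref{potential}.
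\end{proof}

In particular, the nondegenerate locus of $\HG$ is pseudo-hyperk\"ahler. The structure is invariant under the mapping class group, since $\omega_G$ and $\Xi$ are.

The metric is never positive definite when $\dim G>3$, because then $n>3g-3$. It also depends on the branch. For $G=\PSL_m(\C)$, $m\geqslant4$, $g\geqslant3$, some Hitchin representations have both a stable and an unstable nondegenerate minimal surface \cite{SS,DDKP}. Near such a representation, $\omega_G$ belongs to two pseudo-hyperk\"ahler structures of different signatures.

\section{Least area, Hitchin components and hyperbolic 3-manifolds}\label{seccons}

\subsection{The least area metric}

Let $\mathcal U\subset\XS$ be the open set of irreducible representations that are Anosov with respect to some proper parabolic subgroup. We only use the following property \cite[\S5]{GW}: each $\rho\in\mathcal U$ has a neighborhood on which the orbit maps are quasi-isometric embeddings with uniform constants. For $\rho\in\mathcal U$, the \emph{least area} is $\Ar_{\min}(\rho)=\inf_XE(X,\rho)$.

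\begin{theorem}\label{least}
There is an open subset $\mathcal U^\circ\subset\mathcal U$ of full measure, invariant under the mapping class group, on which $\Ar_{\min}$ is smooth and
\[
\omega_1=\re\omega_G~,\qquad\omega_2=-i\partial\bar\partial\Ar_{\min}~,\qquad\omega_3=-\im\omega_G
\]
are the K\"ahler forms of an invariant pseudo-hyperk\"ahler structure. It contains every $\rho\in\mathcal U$ such that $E_\rho$ has a unique minimizer and this minimizer is nondegenerate. At such a point the signature is $(12g-12,\,4n-12g+12)$.
\end{theorem}

\begin{proof}
We first check that $E_\rho$ is proper, locally uniformly in $\rho$ (compare \cite{Lab08}). Fix $X_0\in\TS$. For $\rho$ in a small compact coordinate box $U'\subset\mathcal U$, the translation length of $\rho(\gamma)$ is at least a fixed multiple of the hyperbolic length of $\gamma$ on $X_0$. On simple closed curves, the square of the latter is comparable to the extremal length $\Ext_{X_0}(\gamma)$. Testing $\Ext_X(\gamma)$ with the conformal metric given by $|df|^2$, whose area is $2E(X,\rho)$, we get
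\[
c\,\Ext_{X_0}(\gamma)\leqslant E(X,\rho)\,\Ext_X(\gamma)
\]
with $c>0$ independent of $\gamma$, $X$ and $\rho\in U'$. By Kerckhoff's formula \cite{Ker}, the Teichm\"uller distance from $X_0$ to $X$ is at most $\frac12\log(E(X,\rho)/c)$. So minimizers exist, and for $\rho\in U'$ they all lie in one compact box $C\subset\TS$ of Fenchel--Nielsen coordinates.

Let $\mathcal U^\circ$ be the set of points of $\mathcal U$ near which there is a branch consisting of minimizers. It is open and invariant. Theorem \ref{main} applies to each such branch, with $\Ar=\Ar_{\min}$. The three forms in the statement do not depend on the branch, so the local structures agree and are invariant.

Since $E$ is real analytic, the set of minimizing pairs in $C\times U'$ is globally subanalytic. It surjects onto $U'$. By definable choice and cell decomposition \cite{DM}, it has a section that is analytic outside a closed subanalytic set of positive codimension. Hence $\mathcal U\setminus\mathcal U^\circ$ has measure zero.

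Finally, suppose that $X$ is the unique minimizer of $E_\rho$ and is nondegenerate. By compactness of $C$, the minimizers for nearby representations are close to $X$. They therefore lie on the branch through $(X,\rho)$, and $\ind=\nul=0$.
\end{proof}

For every $G$, the last case includes Fuchsian representations composed with a principal embedding. Their energy is a multiple of the Fuchsian energy, which has a unique and nondegenerate minimum \cite{Wol}.

\subsection{The Lagrangian fibration and Hitchin components}

In this paragraph $G$ is simple and adjoint. Let $P_1=B,P_2,\dots,P_r$ be homogeneous generators of the invariant polynomials on $\mathfrak g$, of degrees $d_j$. Let $\mathcal Q\to\TS$ be the holomorphic vector bundle with fiber $\bigoplus_{j\geqslant2}H^0(X,K_X^{d_j})$. Since $\sum_j(2d_j-1)=\dim G$, its total space has complex dimension $n$. Define
\[
h:\HG\to\mathcal Q~,\qquad h(X,\rho)=\big(X,P_2(\Phi),\dots,P_r(\Phi)\big)~.
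\]

\begin{theorem}\label{fibration}
On the nondegenerate locus, $h$ is $I$-holomorphic. Where it is a submersion, its fibers are Lagrangian for $d\Xi$.
\end{theorem}

\begin{proof}
A holomorphic $d$-differential for the complex structure $\mu\in\Bel$ can be written $\phi\,(dz+\mu\,d\bar z)^d$, and the complex structure of $\mathcal Q$ is the one for which $(\mu,\phi)$ is holomorphic. In these terms $dh(u)=\big(\mu,(dP_j)_\Phi(v^{1,0})\big)$. By invariance, $(dP_j)_\Phi$ vanishes on $[\Phi,\cdot\,]$. So Proposition \ref{coords}$(i)$ gives
\[
dh(u)=\Big(\mu,\ (dP_j)_\Phi\big(w^{1,0}+\partial_A\eta_\mu\big)\Big)_{j\geqslant2}~.
\]
This is complex linear for $I_0:(\mu,w)\mapsto(i\mu,iw)$, which preserves $T_x\HG$ by \eqref{constraint}. The vectors $(0,\Theta\nu)$ lie in $T_x\HG$ by \eqref{isotropic}. They are killed by $dh$, since $(\Theta\nu)^{1,0}=-[\Phi,\eta_\nu]$.

In the coordinates of paragraph \ref{normal}, $I_0$ multiplies $(z,y)$ by $i$, whereas $I$ multiplies $(z,\zeta)$ by $i$. As $\zeta_k=y_k$ for $k>s$, the only nonzero coordinates of $Iu-I_0u$ are among $y_1,\dots,y_s$. So $Iu-I_0u$ has the form $(0,\Theta\nu)$, and $dh(Iu)=i\,dh(u)$.

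For the fibers we follow Hitchin's argument \cite{Hit87b}. The kernel of $dh$ consists of the vectors $(0,w)$ with $(dP_j)_\Phi(w^{1,0})=0$ for all $j\geqslant1$, the case $j=1$ being the equation of $T_x\HG$. Let $\nabla P_j$ be the $B$-gradient of $P_j$. For a $(0,1)$-form $\nu$ with values in $K_X^{1-d_j}$, the $(0,1)$-form $\nu\,\nabla P_j(\Phi)$ is $D''$-closed. By Lemma \ref{hodge}, the projections of these forms span an isotropic subspace $M\subset\V$, and $\ker dh$ is its $\omega$-orthogonal. If $dh$ is onto, this orthogonal has complex dimension $n$, so it equals $M$. By \eqref{om23}, $d\Xi$ vanishes on it.
\end{proof}

Let $\mathrm{Hit}\subset\XS$ be the Hitchin component of the split real form. By Hitchin's parametrization \cite{Hit92}, the minimal surfaces with holonomy in $\mathrm{Hit}$ form a manifold that $h$ maps diffeomorphically onto $\mathcal Q$. This gives it Labourie's complex structure.

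\begin{coro}\label{ranktwo}
In the nondegenerate locus of $\HG$, the surfaces with Hitchin holonomy form a totally geodesic $I$-complex submanifold, Lagrangian for $d\Xi$. The induced complex structure is Labourie's. The induced metric has K\"ahler form $\omega_G$ and signature $(2p,2n-2p)$, where $p=3g-3-\ind$.

If $G$ has rank two, $\mathrm{Hit}\subset\mathcal U^\circ$. Thus an invariant neighborhood of $\mathrm{Hit}$ in $\XS$ carries an invariant pseudo-hyperk\"ahler metric of signature $\big(12g-12,\,4(g-1)(\dim G-3)\big)$.
\end{coro}

\begin{proof}
The real structure of $G$ induces an antiholomorphic involution $\tau$ of $\XS$, whose fixed set near $\mathrm{Hit}$ is $\mathrm{Hit}$. It preserves $E$, hence the branch through a nondegenerate Hitchin point, and $\tau^*\omega_G=\overline{\omega_G}$. So $\tau$ preserves $\omega_1$ and reverses $J$, $\omega_2$ and $\omega_3$. It is therefore an $I$-holomorphic isometry. Its fixed set is totally geodesic and $I$-complex, and $\omega_2$, $\omega_3$ vanish on it. If $T$ is the tangent space of the fixed set, then $T$ and $JT$ are orthogonal, isometric and complementary, which gives the signature. Theorem \ref{fibration} identifies the complex structure.

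Hitchin representations are irreducible and Anosov \cite{Hit92,GW}. In rank two, Labourie \cite{Lab17} proved that the holonomy map $\mathcal Q\to\mathrm{Hit}$ is a diffeomorphism. So $E_\rho$ has a single critical point. By Hitchin's parametrization, $q$ vanishes transversally on $\TS\times\mathrm{Hit}$. A null vector of $H$ is thus a tangent vector to $\mathcal Q$ killed by the holonomy map, and must be zero. Now apply Theorem \ref{least}.
\end{proof}

In rank two, the metric induced on $\mathrm{Hit}$ has the same complex structure and K\"ahler form as that of \cite{ES,CTW}, so the two agree up to normalization.

\subsection{Back to hyperbolic 3-manifolds}

Let $G=\PSL_2(\C)$. The second fundamental form of a minimal immersion is $\II=\re\varphi$, with $\varphi$ a holomorphic quadratic differential. Set $\Psi=(X,\varphi)\in T^*\TS$. We use the pairing $\int\varphi\mu\,dx\,dy$ to define the canonical one-form $\xi$. As in \cite{Lou}, put $\omega_{\mathrm{can}}=d\xi$ and $\omega_{\cal H}=\re\Psi^*\omega_{\mathrm{can}}$. We orient $\HH^3$ so that positive orthonormal frames of $i\mathfrak k$ satisfy $[\mathsf e_1,\mathsf e_2]=i\mathsf e_3$.

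\begin{lemma}\label{rankone}
On any smooth family of minimal immersions in $\HG$, we have $\Xi=\Psi^*\xi$. At an immersion, $\Theta$ is injective.
\end{lemma}

\begin{proof}
Identify the $G_c$-bundles of the family so that the unit normal $\mathsf e_3$ is independent of the parameter. Complete it locally to a fixed positive frame, so that $B(\mathsf e_j,\mathsf e_k)=\frac12\delta_{jk}$. Then $\Phi=\frac12\vartheta\,(\mathsf e_1-i\mathsf e_2)$ for a $(1,0)$-form $\vartheta$, and $A=d+i\sum a_j\mathsf e_j$ for real one-forms $a_j$.

Write $\varphi=\phi\,\vartheta^2$. Since $A$ is the pull-back of the Levi-Civita connection, $-d_A\mathsf e_3=a_2\mathsf e_1-a_1\mathsf e_2$ is the shape operator. This means that $a_2+ia_1=\phi\,\vartheta$. Differentiating $\vartheta\wedge\phi\,\vartheta=0$, we get
\[
B(\Phi\wedge\partial_uA)=\tfrac14\,\vartheta\wedge\partial_u(\phi\,\vartheta)=\tfrac14\,\phi\,\vartheta\wedge\partial_u\vartheta=\tfrac14\,\varphi\mu\,dz\wedge d\bar z~.
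\]
Multiplying by $2i$ and integrating gives $\Xi(u)=\int\varphi\mu\,dx\,dy$.

If $\Theta\mu=0$, then $[\Phi,\eta_\mu]=0$ and $\bar\partial_A\eta_\mu=\mu\Phi$. The centralizer of a nonzero element of $\mathfrak{sl}_2(\C)$ is its span, so $\eta_\mu=\Phi(V)$ for a vector field $V$ of type $(1,0)$. Then $\mu=\bar\partial V$, so $\mu=0$ in $\Bel$.
\end{proof}

With Proposition \ref{forms}, this gives $\omega_{\cal H}=-\im\omega_G$, the identity of \cite{Tau,Lou}. Theorem \ref{main} sharpens it:

\begin{coro}
On a branch of minimal immersions in $\HH^3$,
\[
\omega_{\cal H}=\omega_3=-\im\omega_G~,\qquad \Psi^*\omega_{\mathrm{can}}=\omega_3-i\omega_2~,
\]
and $\met$ has signature $(12g-12-4\ind,\ 4\ind)$. Donaldson's metric on $\AFS$ extends to a positive definite hyperk\"ahler metric, invariant under the mapping class group, on an open subset of full measure of quasi-Fuchsian space $\QFS$.
\end{coro}

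\begin{proof}
By Lemmas \ref{rankone} and \ref{index}, $\nul=0$ on such a branch, so the first statement follows from Theorem \ref{main}. Least area incompressible surfaces in quasi-Fuchsian manifolds are immersed \cite{SY,SU}. Hence the metric of Theorem \ref{least} is positive definite on $\mathcal U^\circ\cap\QFS$. This set contains $\AFS$, where the minimal surface is unique and varies smoothly \cite{Uhl}. There our metric and Donaldson's are both K\"ahler for the complex structure of $\XS$, with a multiple of the area as potential \cite{Tra}. So they agree up to a constant factor.
\end{proof}

\end{document}
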